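\documentclass[11pt,reqno]{amsart}
\usepackage{a4wide,amssymb,esint}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ipot}{\mathbf I}
\newcommand{\Wpot}{\mathbf W}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\lo}{\ell_\circ}
\newcommand{\PV}{\operatorname{P.V.}}

\title[Riesz potential estimates for the fractional $p$-Laplacian]{Gradient Riesz potential estimates for the fractional $p$-Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{{\bf Keywords}: fractional $p$-Laplacian, measure data, Riesz potential, gradient continuity, flux excess.}
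\thanks{{\bf MSC 2020}: Primary 35R09, 35J60. Secondary 35B65, 31C45.}

\begin{document}

\begin{abstract}
For solutions of $(-\Delta_p)^su=\mu$ with a signed measure $\mu$, we bound $|Du|^{p-1}$ pointwise by the linear Riesz potential of $|\mu|$ of order $\beta=sp-p+1$. The estimate holds for $n\ge2$ and all $1<p<\infty$, $0<s<1$ with $sp>p-1$. For $p>2$ it strictly improves the Wolff potential estimate of Li and Zhang. For $p<2$ it appears to be the first gradient potential estimate for this equation. We also estimate the oscillation of $|Du|^{p-2}Du$ and deduce that $u$ is $C^1$ when $\mu\in L^{n/\beta,1}$. An example shows that neither the potential nor the Lorentz condition can be weakened within its natural scale. The proof rests on a decay estimate, linear in the measure, for a nonlocal excess of the flux.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Omega\subset\R^n$ be open and let $\mu$ be a finite signed Radon measure on $\Omega$, extended by zero. This paper concerns interior gradient estimates for
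\begin{equation}\label{eq:main}
(-\Delta_p)^su:=2\PV\int_{\R^n}\frac{|u(x)-u(y)|^{p-2}(u(x)-u(y))}{|x-y|^{n+sp}}\dd y=\mu\qquad\text{in }\Omega .
\end{equation}
Solutions are local SOLA, that is, limits of weak solutions (Definition~\ref{def:sola}). No exterior condition is imposed. Our standing assumptions are
\begin{equation}\label{eq:range}
n\ge2,\qquad 1<p<\infty,\qquad 0<s<1,\qquad sp>p-1 .
\end{equation}
We write $m:=p-1$, $\beta:=sp-m\in(0,1)$ and $F(\xi):=|\xi|^{p-2}\xi$. The Riesz and Wolff potentials of gradient order are
\[
\Ipot(x,R):=\int_0^Rd(x,\rho)\frac{\dd\rho}{\rho},\qquad
\Wpot(x,R):=\int_0^Rd(x,\rho)^{1/m}\frac{\dd\rho}{\rho},\qquad
d(x,\rho):=\frac{|\mu|(B_\rho(x))}{\rho^{n-\beta}} .
\]

\subsection{Background and main difficulties}

For the local $p$-Laplacian, Kilpel\"ainen and Mal\'y \cite{KiMa} bounded solutions by Wolff potentials. Gradient bounds began with Mingione \cite{Min} for quadratic growth and with the Wolff estimate of Duzaar and Mingione \cite{DM11} for $p\ge2$. Kuusi and Mingione \cite{KM13} then showed that the smaller Riesz potential suffices, and they obtained gradient continuity for data in $L^{n,1}$ \cite{KM14}. The singular range is treated in \cite{DM10,DZ,NP}.

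For \eqref{eq:main}, potential estimates for $u$ itself are due to Kuusi, Mingione and Sire \cite{KMS}, and to Nguyen, Ok and Song \cite{NOS} for $p$ near one. Gradient Riesz estimates are known for linear equations \cite{KNS} and for nonlinear equations of quadratic growth \cite{DKLN}. Gradient potential estimates for $p\ne2$ were posed as an open problem in \cite[Section~1.5]{DN} and \cite[Section~1.5]{DKLN}.

Under \eqref{eq:range}, homogeneous solutions are Lipschitz by Biswas and Topp \cite{BT}. They are $C^{1,\alpha}$ for $p\ge2$ by Giovagnoli, Jesus and Silvestre \cite{GJS}, and for $p<2$, provided they are bounded on all of $\R^n$, by Zhang \cite{Zh}. Sharp gradient integrability for data in $L^q$ with $q<n/\beta$ is proved in \cite{BDLM}. For $q>n/\beta$ and $p\ge2$, Giovagnoli and Jesus \cite{GJ} proved $C^{1,\alpha}$ estimates. Estimates below the gradient level are found in \cite{DN,SS}.

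The closest earlier result is that of Li and Zhang \cite{LZ}. For $p>2$, $sp>p-1$ and zero exterior data, they proved that $u\in W^{1,p-1}_{\rm loc}$ and bounded $|\nabla u|$ by $\Wpot$ and an averaged oscillation of $u$. When $sp>n$ they also obtained Fr\'echet differentiability where $\Wpot$ is finite.

Passing from $\Wpot$ to $\Ipot$, and to all $p$, raises three difficulties. First, the $L^{p-1}$ excess used in \cite{LZ} sees the measure through $d^{1/m}$, so its iteration produces $\Wpot$. Second, for $p<2$ the linearized kernel is unbounded near a hyperplane. An $L^1$ comparison estimate then does not control the nonlocal tails. Third, for $p<2$ the estimate of \cite{Zh} involves $\operatorname{osc}_{\R^n}u$, and this quantity is not stable under the rescalings that we need.

\subsection{Main results}

Set
\[
\cA(u;x,R):=\inf_{c\in\R}\left(R^\beta\int_{\R^n}\frac{|u(y)-c|^m}{(R+|y-x|)^{n+sp}}\dd y\right)^{1/m}.
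\]
This is at most a constant times the quantity $\cA_m$ of \cite{LZ}, which is the sum of a mean oscillation and a tail, divided by $R$.

\begin{theorem}[Gradient Riesz potential estimate]\label{thm:riesz}
Assume \eqref{eq:range} and let $u$ be a local SOLA of \eqref{eq:main}. Suppose that $B_R(x_0)\Subset\Omega$ and $\Ipot(x_0,R)<\infty$. Then there is a unique pair $(u_*(x_0),Du(x_0))\in\R\times\R^n$ with
\begin{equation}\label{eq:expansion}
\fint_{B_r(x_0)}|u(y)-u_*(x_0)-Du(x_0)\cdot(y-x_0)|^m\dd y=o(r^m)\qquad\text{as }r\to0,
\end{equation}
and, with $C=C(n,p,s)$,
\begin{equation}\label{eq:riesz}
|Du(x_0)|^{p-1}\le C\left[\cA(u;x_0,R)^{p-1}+\int_0^R\frac{|\mu|(B_\rho(x_0))}{\rho^{n-\beta}}\frac{\dd\rho}{\rho}\right].
\end{equation}
If $p>2-\beta/n$, then $u\in W^{1,q}_{\rm loc}(\Omega)$ for $1\le q<nm/(n-\beta)$, and every such $x_0$ is an $L^q$-Lebesgue point of $\nabla u$ with value $Du(x_0)$. If $sp>n$, the continuous representative of $u$ is Fr\'echet differentiable at every such $x_0$.
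\end{theorem}

For $p>2$, a dyadic decomposition gives $\Ipot(x,R)^{1/m}\le C\Wpot(x,2R)$. Hence Theorem~\ref{thm:riesz} contains both main theorems of \cite{LZ}. The gain is strict: if $d(x_0,\rho)\simeq|\log\rho|^{-a}$ with $1<a\le p-1$, then $\Ipot$ is finite at $x_0$ and $\Wpot$ is not.

\begin{theorem}[Oscillation and continuity of the gradient]\label{thm:osc}
Let $u$ be as above. There are $\sigma\in(0,1)$ and $C$, depending only on $n,p,s$, with the following property. If $B_R(x)\Subset\Omega$, $|x-y|\le R/4$, and $\Ipot(\cdot,R)$ is finite at $x$ and $y$, then
\begin{equation}\label{eq:osc}
\begin{aligned}
|F(Du(x))-F(Du(y))|\le{}&C\Big(\frac{|x-y|}R\Big)^\sigma\cA(u;x,R)^{p-1}\\
&+C\sum_{\xi\in\{x,y\}}\int_0^R\min\Big\{1,\frac{|x-y|}\rho\Big\}^\sigma d(\xi,\rho)\frac{\dd\rho}\rho .
\end{aligned}
\end{equation}
If $\Ipot(\cdot,r)\to0$ locally uniformly as $r\to0$, and in particular if $\mu\in L^{n/\beta,1}_{\rm loc}(\Omega)$, then $u\in C^1(\Omega)$. If $d(x,\rho)\le C_0\rho^a$ for some $a>0$ and all $x,\rho$, then $\nabla u$ is locally H\"older continuous.
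\end{theorem}

With $\mu=0$ and $p<2$, this removes the global boundedness assumption from \cite[Theorem~1.1]{Zh}; compare \cite[Remark~1.2]{Zh}.

\begin{proposition}[Optimality]\label{prop:sharp}
Assume \eqref{eq:range} and let $q>1$. There is a weak solution of \eqref{eq:main} in $B_1$ whose gradient is unbounded near the origin, although $\mu\in L^{n/\beta,q}(B_1)$ and $\sup_x\int_0^1d(x,\rho)^q\dd\rho/\rho<\infty$.
\end{proposition}

The choice $q=1/m$ shows that the Wolff estimate of \cite{LZ} is false for $p<2$.

The homogeneous results that we import are listed in Lemma~\ref{lem:known}. Two of them come from preprints: the $C^{1,\alpha}$ estimate of \cite{GJS}, used only for $p\ge2$, and the Liouville theorem of \cite{Zh}, used only for $p<2$. We do not track the constants as $s\to1$.

\subsection{Strategy of proof}

Let $J(t):=|t|^{p-2}t$. We measure the distance from $u$ to an affine function $\ell$ by a weighted $L^1$ norm of $J(u-c)-J(\ell-c)$, maximized over the local values $c$ of $\ell$. This excess $\cE$ has the homogeneity of $\mu$. Proposition~\ref{prop:step} shows that it is halved at a smaller radius, up to an error $Cd$. Since $\cE$ controls the increments of $F(\nabla\ell)$, summation gives both theorems.

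Several ideas are borrowed. The alternative between a degenerate regime and a regime with a linearized comparison estimate comes from \cite{KM13}. Flux excesses for local equations appear in \cite{AKM,BCDKS}. From \cite{LZ} we take the exact subtraction of affine functions, the division according to the size of the slope, and the use of exterior interactions in the comparison estimate. Lemma~\ref{lem:modulus} follows the compactness scheme of \cite{Zh}. The new ingredients are the excess $\cE$, the comparison estimate of Lemma~\ref{lem:comparison}, the linear bounds of Lemma~\ref{lem:flat}, and the estimate on thin slabs in Lemma~\ref{lem:slab}, which overcomes the singular kernel.

Section~\ref{sec:prelim} collects the tools. Sections~\ref{sec:comparison} and~\ref{sec:homogeneous} treat the comparison and the homogeneous estimates. The decay of $\cE$ is proved in Section~\ref{sec:decay}, the theorems in Section~\ref{sec:proofs}, and Proposition~\ref{prop:sharp} in Section~\ref{sec:sharp}.

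\section{Preliminaries}\label{sec:prelim}

Constants depend on $n,p,s$, and subscripts indicate further dependence. The symbol $\simeq$ denotes two-sided bounds with such constants. We put $B_r:=B_r(0)$ and
\[
\delta g(x,y):=g(x)-g(y),\qquad m_*:=\min\{1,m\},\qquad\gamma:=\max\{2-p,0\},\qquad\lo(y):=y_1 .
\]

\subsection{Weak solutions and SOLA}

Let $T(g):=\int_{\R^n}|g|^m(1+|y|)^{-n-sp}\dd y$ and $L^m_{sp}:=\{g:T(g)<\infty\}$. A \emph{weak solution} of \eqref{eq:main} is a function $u\in W^{s,p}_{\rm loc}(\Omega)\cap L^m_{sp}$ with
\[
\iint_{\R^n\times\R^n}\frac{J(\delta u)\,\delta\varphi}{|x-y|^{n+sp}}\dd x\dd y=\int\varphi\dd\mu\qquad\text{for all }\varphi\in C_c^\infty(\Omega).
\]
If $\mu=0$, we call $u$ \emph{$(s,p)$-harmonic}. Affine functions belong to $L^m_{sp}$ because $sp>m$, and they are $(s,p)$-harmonic because $J$ is odd.

\begin{definition}\label{def:sola}
A function $u\in L^m_{sp}$ is a \emph{local SOLA} of \eqref{eq:main} if there are weak solutions $u_j$ in $\Omega$, with measures $\mu_j\rightharpoonup\mu$ as data, such that $T(u_j-u)\to0$ and $\limsup_j|\mu_j|(B)\le|\mu|(\overline B)$ for every ball $B\Subset\Omega$.
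\end{definition}

This class contains all weak solutions and the SOLA of \cite{KMS,LZ}. For existence when $p\le2-s/n$, see \cite{NOS}.

\subsection{Algebraic inequalities}

For $\lambda,t\ge0$ let $\phi_\lambda(t):=(\lambda+t)^{p-2}t$; such shifted functions go back to \cite{DE}. It is standard that
\begin{equation}\label{eq:J}
|J(a+b)-J(a)|\simeq\phi_{|a|}(|b|),\qquad|F(\xi)-F(\xi')|\simeq\phi_{|\xi|}(|\xi-\xi'|).
\end{equation}
The function $\phi_\lambda$ is increasing, $\phi_\lambda(t+t')\le C(\phi_\lambda(t)+\phi_\lambda(t'))$, and $\phi_\lambda(\tau t)\le\tau^{m_*}\phi_\lambda(t)$ for $\tau\le1$. It is nondecreasing in $\lambda$ if $p\ge2$. If $p<2$, it is nonincreasing in $\lambda$ and $\phi_\lambda(t)\simeq\min\{\lambda^{-\gamma}t,t^m\}$. According as $t/\lambda$ is small or not, we obtain for every $\tau>0$
\begin{equation}\label{eq:young}
t^m\le\tau\lambda^m+C_\tau\phi_\lambda(t),\qquad\phi_\lambda(t)\le\tau\lambda^m+C_\tau t^m .
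\end{equation}
If $D$ is convex and $\partial_1g\ge1/2$ in $D$, integration in $y_1$ gives
\begin{equation}\label{eq:level}
\int_{D\cap B_\rho(\xi)}|g|^{-\gamma}\dd y\le C\rho^{n-\gamma}.
\end{equation}

For a symmetric kernel $A$, write $\cB_A(z,\varphi):=\iint A\,\delta z\,\delta\varphi\dd x\dd y$. If $\ell$ is affine, the equation $(-\Delta_p)^s(\ell+z)=f$ is equivalent to $\cB_A(z,\varphi)=\int f\varphi$, where, as in \cite[Lemma~3.3]{LZ},
\begin{equation}\label{eq:lin}
A=A_{\ell,z}:=\frac{m\int_0^1|\delta\ell+t\delta z|^{p-2}\dd t}{|x-y|^{n+sp}}\simeq\frac{(|\delta\ell|+|\delta z|)^{p-2}}{|x-y|^{n+sp}} .
\end{equation}
The model kernel is $A_{\lo,0}(x,y)=K(x-y)$ with $K(h):=m|h_1|^{p-2}|h|^{-n-sp}$. It is homogeneous of degree $-n-1-\beta$ and integrable on spheres.

\subsection{The flux excess}

For $c\in\R$ define the pseudometric
\[
\Delta_c(f,g;x,r):=r^\beta\int_{\R^n}\frac{|J(f-c)-J(g-c)|}{(r+|y-x|)^{n+sp}}\dd y .
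\]
For an affine function $\ell$ with slope $a$, set
\begin{align*}
\cE(u,\ell;x,r)&:=\sup\big\{\Delta_c(u,\ell;x,r):|c-\ell(x)|\le r|a|\big\},\\
E(u,\ell;x,r)&:=r^\beta\int_{\R^n}\frac{\phi_{r|a|+|a\cdot(y-x)|}(|u-\ell|)}{(r+|y-x|)^{n+sp}}\dd y .
\end{align*}
Let $O$ be orthogonal. The substitution $u\mapsto(u(x+rO\,\cdot)-b)/(\lambda r)$, applied to $\ell$ as well, preserves the form of \eqref{eq:main}. It maps $B_r(x)$ to $B_1$ and multiplies $\cE$, $E$ and $d$ by the same factor $\lambda^{-m}$. We refer to it as \emph{scaling}.

\begin{lemma}\label{lem:excess}
Let $u\in L^m_{sp}$, let $\ell,\ell'$ be affine with slopes $a,a'$, and let $0<\theta r\le\rho\le r$.
\begin{enumerate}
\item[(i)] $\fint_{B_r(x)}\phi_{|a|}(|u-\ell|/r)\dd y\le CE(u,\ell;x,r)\le C\cE(u,\ell;x,r)$.
\item[(ii)] If $B_\rho(x')\subset B_r(x)$, then $\cE(u,\ell;x',\rho)\le C_\theta\cE(u,\ell;x,r)$, and the same holds for $E$.
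\item[(iii)] With $t:=|a-a'|+|\ell(x)-\ell'(x)|/r$, one has $\phi_{|a|}(t)\le C_\theta[\cE(u,\ell;x,r)+\cE(u,\ell';x,\rho)]$.
\item[(iv)] $\cE(u,\ell;x,r)$ is finite and continuous in $(u,\ell)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first inequality in (i) follows by restricting the integral to $B_r(x)$. For every $y$, one of the levels $c=\ell(x)\pm r|a|$ satisfies $|\ell(y)-c|=r|a|+|a\cdot(y-x)|$, so \eqref{eq:J} gives the second. In (ii) the weights and shifts are comparable, and the intervals of admissible levels are nested.

For (iii), we have $|\ell-\ell'|\ge tr/C_\theta$ on a fixed portion of $B_\rho(x)$. At each point of this portion, $|u-\ell|$ or $|u-\ell'|$ is at least $tr/(2C_\theta)$. Now use (i) and $\phi_{|a|}(t)\simeq\phi_{|a'|}(t)$.

Finally, by \eqref{eq:J} and \eqref{eq:young}, the map $g\mapsto J(g)$ is continuous from $L^m_{sp}$ to $L^1((1+|y|)^{-n-sp}\dd y)$. This gives (iv).
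\end{proof}

\subsection{Interior regularity}

We use the absorption lemma of Simon \cite{Si}.

\begin{lemma}\label{lem:absorb}
Let $S(B)$ denote the supremum norm or a H\"older seminorm of a fixed function on $B$, and let $S(B_r)<\infty$. For $N>0$ there is $\tau_0(n,N)>0$ such that, if
\[
S(B_{\rho/8}(\xi))\le\tau_0S(B_\rho(\xi))+H\rho^{-N}\qquad\text{whenever }B_\rho(\xi)\subset B_r,
\]
then $S(B_{r/2})\le C_NHr^{-N}$.
\end{lemma}

\begin{proof}
Let $Q$ be the supremum of $\rho^NS(B_{\rho/2}(\xi))$ over these balls. Cover $B_{\rho/2}(\xi)$ by $C(n)$ balls of radius $\rho/32$ centred in it. The hypothesis gives $Q\le C_N(\tau_0Q+H)$.
\end{proof}

\begin{lemma}\label{lem:known}
Assume \eqref{eq:range}, and let $v$ be $(s,p)$-harmonic in $B_2$. Put $H:=\|v\|_{L^\infty(B_2)}+T(v)^{1/m}$.
\begin{enumerate}
\item[(a)] {\rm(\cite[Theorem~1.1]{DKP}, \cite{KKP})} $\|v\|_{L^\infty(B_{1/2})}\le C(\|v\|_{L^p(B_1)}+T(v)^{1/m})$.
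\item[(b)] {\rm(\cite[Proposition~1.5 and Theorem~2.1]{BT})} $\|v\|_{C^{0,1}(B_1)}\le CH$.
\item[(c)] {\rm(\cite[Theorem~1.1]{GJS})} If $p\ge2$, then $\|v\|_{C^{1,\alpha}(B_1)}\le CH$ for some $\alpha(n,p,s)>0$.
\item[(d)] {\rm(\cite[Section~4]{Zh})} If $p<2$, every globally Lipschitz $(s,p)$-harmonic function in $\R^n$ is affine.
\end{enumerate}
\end{lemma}

Suppose that $v$ is $(s,p)$-harmonic in $B_1$ and $T(v)\le1$. Rescaling (a) and using $|v|^p\le|v|^m\sup|v|$, we get
$\sup_{B_{\rho/8}(\xi)}|v|\le\tau\sup_{B_\rho(\xi)}|v|+C_\tau\rho^{-n/m}$ whenever $B_{2\rho}(\xi)\subset B_1$. Lemma~\ref{lem:absorb}, parts (b) and (c), and a covering argument yield
\begin{equation}\label{eq:lip}
\|v\|_{C^{0,1}(B_{7/8})}\le C,\qquad\text{and}\qquad\|v\|_{C^{1,\alpha}(B_{7/8})}\le C\quad\text{if }p\ge2 .
\end{equation}

\subsection{A Cordes--Nirenberg estimate}

Estimates of this type for singular kernels are studied in \cite{FR}. We need a version with rough data, so we prove it directly. Fix $\beta<\kappa'<\kappa<\min\{1,sp\}$, and note that $\kappa\le1+\beta-\gamma$. For a function $f$, extended by zero outside its domain, put
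\[
\|f\|_*:=\sup_{\xi\in\R^n,\ 0<\rho\le1}\rho^\gamma\fint_{B_\rho(\xi)}|f|\dd y .
\]
We write $A\in\mathcal K(\varpi)$ if $A$ is symmetric, $0\le A\le C_0(K(x-y)+|x-y|^{-n-1-\beta})$, and
\begin{equation}\label{eq:close}
\int_{R<|x-y|<2R}|A(x,y)-K(x-y)|\dd y\le\varpi R^{-1-\beta}\qquad\text{for all }x\in\R^n,\ R>0 .
\end{equation}
Here $C_0=C_0(p)$ is a fixed large constant.

\begin{lemma}\label{lem:linear}
Let $0<r\le1$, $A\in\mathcal K(\varpi)$ and $Z\in C_c^1(\R^n)$. Suppose that $\cB_A(Z,\varphi)=\int f\varphi$ for all $\varphi\in C_c^\infty(B_r)$.
\begin{enumerate}
\item[(a)] If $f=f_1+f_2$, then $Z=U_1+U_2$ in $B_{r/2}$, where
\[
\|U_1\|_{C^{1,\beta}}\le C_r\big(\|Z\|_{C^{\kappa'}(\R^n)}+\|f_1\|_\infty\big),\qquad
\|U_2\|_{C^\kappa}\le C_r\big(\varpi[Z]_{C^\kappa(\R^n)}+\|f_2\|_*\big).
\]
\item[(b)] If $\varpi\le\varpi_0(n,p,s)$, then $\|Z\|_{C^\kappa(B_{r/2})}\le C_r(\|Z\|_{L^1(\R^n)}+\|f\|_*)$.
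\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $L$ be the operator of the form $\cB_K$. Its symbol $2\int(1-\cos\xi\cdot h)K(h)\dd h$ is positive for $\xi\ne0$ and homogeneous of degree $1+\beta$. Take a Littlewood--Paley decomposition $W=\sum_{j\ge0}\omega_j*W$ with $\omega_j=2^{jn}\omega(2^j\cdot)$ for $j\ge1$, where $\widehat\omega\in C_c^\infty(\R^n\setminus\{0\})$.

The operator $L$ maps Schwartz functions into $L^1$. Hence, on $\operatorname{supp}\widehat\omega$, its symbol is the Fourier transform of an $L^1$ function. By Wiener's local inversion lemma \cite{RS}, there is $g_0\in L^1$ such that $\psi:=g_0*\omega$ satisfies $L\psi=\omega$. In particular,
\[
\psi^\sharp(x):=\sup_{B_1(x)}(|\psi|+|\nabla\psi|)\in L^1(\R^n).
\]
With $\psi_j:=2^{jn}\psi(2^j\cdot)$ we have $\omega_j*W(x)=2^{-j(1+\beta)}\cB_K(W,\psi_j(x-\cdot))$ for $j\ge1$.

Choose $\chi\in C_c^\infty(B_r)$ equal to one on $B_{r/2}$, and let $W:=\chi Z$. The product rule gives $\cB_K(W,\varphi)=\cB_K(Z,\chi\varphi)+\int g\varphi$, with
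\[
g:=Z\,L\chi-2\int\delta\chi\,\delta Z\,K\dd y,\qquad\|g\|_\infty\le C_r\|Z\|_{C^{\kappa'}},
\]
because $\kappa'>\beta$. Therefore
\begin{equation}\label{eq:split}
\cB_K(W,\varphi)=\int(g+\chi f_1)\varphi+\int f_2\chi\varphi+\cB_{K-A}(Z,\chi\varphi).
\end{equation}
Take $\varphi=\psi_j(x-\cdot)$, and put $\rho:=2^{-j}$ and $\Theta(y):=\rho^{-n}\psi^\sharp((x-y)/\rho)$. Then $\|\Theta\|_{L^1}\le C$ and
\[
|\varphi(y)|\le\fint_{B_\rho(y)}\Theta,\qquad|\delta(\chi\varphi)(y,y')|\le C_r\min\{1,|y-y'|/\rho\}\big(\Theta(y)+\Theta(y')\big).
\]
The first bound shows that the second term on the right of \eqref{eq:split} is at most $C_r\|f_2\|_*\rho^{-\gamma}$. By the second bound, symmetry and \eqref{eq:close}, the third term is at most
\[
C_r\varpi[Z]_{C^\kappa}\sum_{R\in2^{\mathbb Z}}R^{\kappa-1-\beta}\min\{1,R/\rho\}\le C_r\varpi[Z]_{C^\kappa}\,\rho^{\kappa-1-\beta}.
\]

Define $U_1:=\omega_0*W+\sum_{j\ge1}2^{-j(1+\beta)}\psi_j*(g+\chi f_1)$ and $U_2:=W-U_1$. Both are sums of blocks with frequencies $|\xi|\le C2^j$. The blocks of $U_1$ are bounded by $C_r2^{-j(1+\beta)}(\|Z\|_{C^{\kappa'}}+\|f_1\|_\infty)$. Those of $U_2$ are bounded by $C_r2^{-j\kappa}(\varpi[Z]_{C^\kappa}+\|f_2\|_*)$. Bernstein's inequality and summation give (a).

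(b) Let $B_\rho(\xi)\subset B_r$ and $Z':=Z(\xi+\rho\,\cdot)$. The kernel $A'(x,y):=\rho^{n+1+\beta}A(\xi+\rho x,\xi+\rho y)$ belongs to $\mathcal K(\varpi)$. Choose $\chi\in C_c^\infty(B_1)$ equal to one on $B_{1/2}$. Then $\chi Z'$ solves the equation with kernel $A'$ in $B_{1/4}$, with right-hand side
\[
f'(x)=\rho^{1+\beta}f(\xi+\rho x)+2\int A'(x,y)(1-\chi(y))Z'(y)\dd y .
\]
In this integral $A'\le C(1+|x_1-y_1|^{-\gamma})$, so \eqref{eq:level} gives $\|f'\|_*\le C\|f\|_*+C\rho^{-n}\|Z\|_{L^1}$. Apply (a) with $f_1=0$, together with the interpolation inequality
$\|Z'\|_{C^{\kappa'}(B_1)}\le\tau[Z']_{C^\kappa(B_1)}+C_\tau\|Z'\|_{L^1(B_1)}$. For $\varpi\le1$ we obtain
\[
[Z]_{C^\kappa(B_{\rho/8}(\xi))}\le C(\varpi+\tau)[Z]_{C^\kappa(B_\rho(\xi))}+C_\tau\rho^{-n-\kappa}\big(\|Z\|_{L^1}+\|f\|_*\big).
\]
Lemma~\ref{lem:absorb} bounds the seminorm on $B_{r/2}$, and interpolation bounds the full norm.
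\end{proof}

\section{Harmonic replacement and comparison estimates}\label{sec:comparison}

Let $u$ be a weak solution of \eqref{eq:main} in a neighbourhood of $\overline{B_1}$. Its \emph{replacement} is the unique $v\in u+W_0^{s,p}(B_1)$ that is $(s,p)$-harmonic in $B_1$; see \cite{BLS,KKP}. We write $w:=u-v$ and $M:=|\mu|(B_1)$.

\begin{lemma}\label{lem:comparison}
Let $\ell$ be affine, $\lambda:=|\nabla\ell|$ and $E:=E(u,\ell;0,1)$. For every $\tau>0$,
\begin{equation}\label{eq:comparison}
\int_{B_1}\phi_\lambda(|w|)\dd x\le\tau E+C_\tau M .
\end{equation}
Consequently, $E(v,\ell;0,1)\le C(E+M)$.
\end{lemma}

\begin{proof}
We start as in \cite[Lemma~3.4]{LZ}. The function $w_t:=\max\{-1,\min\{w/t,1\}\}$ is a limit in $W^{s,p}(\R^n)$ of functions in $C_c^\infty(B_1)$ bounded by one. Subtracting the two equations therefore gives
\[
\iint\frac{[J(\delta u)-J(\delta v)]\,\delta w_t}{|x-y|^{n+sp}}\dd x\dd y\le M .
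\]
The integrand is nonnegative. Keep only the pairs with $x\in B_1$ and $y\in D:=B_2\setminus B_1$, and let $t\to0$. By \eqref{eq:J},
\begin{equation}\label{eq:exterior}
\int_{B_1}\int_D\phi_{|u(x)-u(y)|}(|w(x)|)\dd y\dd x\le CM .
\end{equation}
We may assume $\ell(0)=0$. Note that $\int_{B_2}\phi_\lambda(|u-\ell|)\le CE$.

Let $p\ge2$. Suppose first that $E\le c_0\lambda^m$ with $c_0$ small. Then $|u-\ell|\le\lambda/8$ outside a small subset of $D$. For each $x$, we have $|\ell(y)-u(x)|\ge\lambda/4$ on one of the two sets $D\cap\{\pm\ell\ge\lambda/4\}$. Hence $|u(x)-u(y)|\ge\lambda/8$ on a fixed portion of $D$, and \eqref{eq:exterior} gives $\int\phi_\lambda(|w|)\le CM$. If instead $E>c_0\lambda^m$, combine \eqref{eq:young} with the bound $\int|w|^m\le CM$, which also follows from \eqref{eq:exterior}.

Let $p<2$ and $\Lambda:=\lambda+E^{1/m}$. By \eqref{eq:young} and Chebyshev's inequality, $|u|\le C\Lambda$ on half of $D$. Thus \eqref{eq:exterior} gives $\int_{B_1}\phi_{\Lambda+|u-\ell|}(|w|)\le CM$. Where $|w|\le\tau|u-\ell|$, we have $\phi_\Lambda(|w|)\le\tau^m\phi_\lambda(|u-\ell|)$. Elsewhere $\phi_\Lambda(|w|)\le C_\tau\phi_{\Lambda+|u-\ell|}(|w|)$. Therefore
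\[
\int_{B_1}\phi_\Lambda(|w|)\dd x\le C\tau^mE+C_\tau M .
\]
If $E\le\lambda^m$, then $\Lambda\simeq\lambda$ and \eqref{eq:comparison} follows. Otherwise $\Lambda^m\le CE$, and we use $\phi_\lambda(t)\le t^m\le\tau'\Lambda^m+C_{\tau'}\phi_\Lambda(t)$, choosing first $\tau'$ and then $\tau$.

The last assertion holds because $w=0$ outside $B_1$.
\end{proof}

\section{Homogeneous affine approximation}\label{sec:homogeneous}

\subsection{Uniform continuity of the gradient}

\begin{lemma}\label{lem:modulus}
There is a bounded nondecreasing function $\omega$ with $\omega(0+)=0$, depending only on $n,p,s$, with the following property. If $v$ is $(s,p)$-harmonic in $B_1$ and $T(v)\le1$, then $v\in C^1(B_{1/2})$ and $|\nabla v(x)-\nabla v(y)|\le\omega(|x-y|)$ in $B_{1/2}$.
\end{lemma}

\begin{proof}
For $p\ge2$ this is \eqref{eq:lip}. Let $p<2$. Multiply $v$ by a cutoff in $C_c^\infty(B_{7/8})$ that equals one on $B_{3/4}$. By \eqref{eq:lip}, the product $V$ is $\Lambda$-Lipschitz on $\R^n$ and satisfies $|(-\Delta_p)^sV|\le\Lambda$ in $B_{5/8}$, with $\Lambda=\Lambda(n,p,s)$. Fix $q>\max\{2,1/m\}$ and define
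\[
\Psi(V,\ell;x,r):=\left(\int_{\R^n}\Big(\frac{|V-\ell|}{r+|y-x|}\Big)^q\frac{r^\beta\dd y}{(r+|y-x|)^{n+\beta}}\right)^{1/q}.
\]

\smallskip\noindent\textbf{Step 1: improvement at nonzero slopes.}
We claim that for each $\lambda\in(0,1)$ there are $\theta,\eps_*\in(0,1)$, with $\theta^\beta\le1/2$, for which the following holds. Let $V$ be any $\Lambda$-Lipschitz function, and suppose that
\[
|\nabla\ell|\ge\lambda,\qquad\Psi(V,\ell;0,1)\le\eps\le\eps_*,\qquad|(-\Delta_p)^sV|\le\eps\ \text{ in }B_1 .
\]
Then $\Psi(V,\ell';0,\theta)\le\eps/2$ for some affine $\ell'$.

In this step constants may depend on $\lambda$, but not on $\theta$. Suppose that the claim fails for a given $\theta$ along a sequence $V_j=\ell_j+\eps_jz_j$ with $\eps_j\to0$. The slopes are bounded, so we may assume $\ell_j=a_jy_1$ with $a_j\to a\ge\lambda$. By \eqref{eq:lin}, $\cB_{A_j}(z_j,\varphi)=\int g_j\varphi$ in $B_1$, where $|g_j|\le1$ and
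\[
C^{-1}|x-y|^{-n-1-\beta}\le A_j(x,y)\le CK(x-y).
\]
Since $\eps_jz_j\to0$ in $L^q_{\rm loc}$, we have $A_j\to a^{p-2}K$ almost everywhere along a subsequence. Since $\gamma q/(q-1)<1$, H\"older's inequality gives
\begin{equation}\label{eq:qtail}
\sup_{x\in B_1}\int_{|x-y|>\rho}K(x-y)|z_j(y)|\dd y\le C_\rho .
\end{equation}

Test with $\chi^2|z_j|^{t-2}z_j$, where $t\in\{2,q\}$ and $\chi\in C_c^\infty(B_{3/4})$ equals one on $B_{1/2}$. On $B_1\times B_1$ use the usual inequality of Moser's iteration,
\[
\delta z\,\delta(\chi^2|z|^{t-2}z)\ge C^{-1}\big(\chi(x)^2+\chi(y)^2\big)\big|\delta(|z|^{t/2-1}z)\big|^2-C|\delta\chi|^2\big(|z(x)|^t+|z(y)|^t\big).
\]
On the remaining pairs use \eqref{eq:qtail}. It follows that $z_j$ and $|z_j|^{q/2-1}z_j$ are bounded in $H^{(1+\beta)/2}(B_{1/2})$. Hence a subsequence of $z_j$ converges in $L^q(B_{1/2})$.

Let $Y_j:=\chi'z_j$, where $\chi'\in C_c^\infty(B_{1/2})$ equals one on $B_{3/8}$, and let $Y$ be the limit of $Y_j$. By \eqref{eq:qtail}, $Y_j$ solves the equation with kernel $A_j$ in $B_{1/4}$ with a uniformly bounded right-hand side. Plancherel's theorem gives $\cB_K(Y_j,Y_j)\le C$. By the Cauchy--Schwarz inequality and dominated convergence, for $\varphi\in C_c^\infty(B_{1/4})$,
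\[
|\cB_{A_j-a^{p-2}K}(Y_j,\varphi)|^2\le C\iint\Big|\frac{A_j}K-a^{p-2}\Big|^2K|\delta\varphi|^2\dd x\dd y\longrightarrow0 .
\]
Thus $|LY|\le C$ in $B_{1/4}$. Lemma~\ref{lem:linear}(b) with $A=K$, applied to mollifications of $Y$, gives an interior $C^\kappa$ bound. A further cutoff changes the right-hand side by a bounded function, as in \eqref{eq:qtail}. Lemma~\ref{lem:linear}(a) with $\varpi=0$ and $f_2=0$ then gives $\|Y\|_{C^{1,\beta}(B_{r_*})}\le C$ for a fixed small $r_*$.

Let $P$ be the tangent affine function of $Y$ at the origin. Splitting the integral at $r_*$, we find
\[
\limsup_{j\to\infty}\eps_j^{-q}\Psi(V_j,\ell_j+\eps_jP;0,\theta)^q\le C\int_{B_{r_*}}\frac{\theta^\beta|y|^{\beta q}\dd y}{(\theta+|y|)^{n+\beta}}+C\theta^\beta\le C\theta^\beta .
\]
This is a contradiction if $\theta$ is small.

\smallskip\noindent\textbf{Step 2: flatness at small scales.}
We claim that $\inf_\ell\Psi(V,\ell;x,\rho)\to0$ as $\rho\to0$, uniformly in $v$ and in $x\in B_{1/2}$. Any sequence $(V_j(x_j+\rho_j\cdot)-V_j(x_j))/\rho_j$ with $\rho_j\to0$ has a subsequence converging locally uniformly to a $\Lambda$-Lipschitz function. The right-hand sides are bounded by $\Lambda\rho_j^\beta$, so the limit is $(s,p)$-harmonic in $\R^n$ by dominated convergence. It is affine by Lemma~\ref{lem:known}(d). Dominated convergence in $\Psi$ proves the claim.

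\smallskip\noindent\textbf{Step 3: conclusion.}
Fix $\lambda\in(0,1)$, and take $\theta,\eps_*$ from Step~1. Suppose that $\Psi(V,\ell;x,\rho)$ and $\Psi(V,\ell';x',\rho')$ are at most $\eps$, where $|x-x'|\le\rho$ and $\theta\rho\le\rho'\le\rho$. Then $|\nabla\ell-\nabla\ell'|\le C_\lambda\eps$. Choose $\eps\le\eps_*$ with $C_\lambda\eps\le\lambda/2$. Then choose $r\le1/8$ with $\Lambda r^\beta\le\eps$, so small that the infimum in Step~2 is less than $\eps$ for all $\rho\le r$.

For $x\in B_{1/2}$, select affine functions $\ell_i$ with $\Psi(V,\ell_i;x,\theta^ir)\le\eps$ for $i=0,1,\dots$. If some slope has modulus at least $2\lambda$, select the functions after the first such index by Step~1 instead. From then on the bound for $\Psi$ is halved at each step, so the slopes move by at most $\lambda$ in total and Step~1 remains applicable. In all cases $|\nabla\ell_i-\nabla\ell_0|\le6\lambda$ for every $i$.

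If $V$ is differentiable at $x$, then $\Psi$ tends to zero for the tangent affine function, and so $|\nabla V(x)-\nabla\ell_0|\le7\lambda$. Hence $|\nabla V(x)-\nabla V(x')|\le15\lambda$ for all points of differentiability in $B_{1/2}$ with $|x-x'|\le r$. Since $r$ depends only on $\lambda,n,p,s$, the lemma follows.
\end{proof}

\subsection{Linear bounds near an affine function}

\begin{lemma}\label{lem:flat}
There are $\eps_1>0$ and a nondecreasing function $\varpi$ with $\varpi(0+)=0$ for which the following holds. Let $v$ be $(s,p)$-harmonic in $B_1$ and let $E(v,\lo;0,1)\le\eps\le\eps_1$.
\begin{enumerate}
\item[(a)] $\|v-\lo\|_{C^\kappa(B_{1/8})}\le C\eps$.
\item[(b)] Suppose that $u=v$ outside $B_1$ and $\cE(u,\lo;0,1)\le\eps$. Put $X:=\int_{B_1}\phi_1(|u-v|)$. Then there is an affine $\ell'$ with $|\ell'-\lo|\le C\eps(1+|y|)$ in $\R^n$ and
\[
|v-\ell'|\le C\big(\eps|y|^{1+\beta}+\varpi(\eps)\eps+X\big)\qquad\text{in }B_{1/32}.
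\]
\end{enumerate}
\end{lemma}

\begin{proof}
Put $z:=v-\lo$. We have $T(v)\le C$ by \eqref{eq:young}, and $\int_{B_1}\phi_1(|z|)\le C\eps$. By \eqref{eq:lip}, Lemma~\ref{lem:modulus} and the Arzel\`a--Ascoli theorem, $\|z\|_{C^1(B_{1/2})}$ tends to zero uniformly as $\eps\to0$. For small $\eps_1$ we therefore have $|v|\le1$ and $\partial_1v\ge1/2$ in $B_{1/2}$, and $\|z\|_{L^1(B_{1/2})}\le C\eps$.

For $\varrho\in\{1/2,1/8\}$, take $\chi\in C_c^\infty(B_\varrho)$ with $0\le\chi\le1$ and $\chi=1$ on $B_{2\varrho/3}$. Set $Z:=\chi z$ and $A:=A_{\lo,Z}$. Let $\eta\le1/4$ be a bound for $\|\nabla Z\|_\infty$ that tends to zero with $\eps$. The upper bound in the definition of $\mathcal K$ follows from \eqref{eq:lin}. Where $|x_1-y_1|\ge\sqrt\eta\,|x-y|$, we have $|A-K|\le C\sqrt\eta\,K$. The remaining directions contribute at most $C\eta^{m_*/2}R^{-1-\beta}$ to \eqref{eq:close}. Thus $A\in\mathcal K(\varpi(\eps))$ with $\varpi(\eps):=C\eta^{m_*/2}$.

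In $B_{\varrho/2}$ we have $\cB_A(Z,\varphi)=\int f\varphi$, where
\[
f(x)=2\int_{|y|>2\varrho/3}\frac{J(v(x)-\lo(y)-Z(y))-J(v(x)-v(y))}{|x-y|^{n+sp}}\dd y .
\]
Since $\lo+Z$ lies between $\lo$ and $v$, the monotonicity of $J$ gives
\begin{equation}\label{eq:f}
|f(x)|\le C\Delta_{v(x)}(v,\lo;0,1).
\end{equation}
We claim that, for real numbers $b,b'$ and with the norm taken over $B_{1/4}$,
\begin{equation}\label{eq:morrey}
\|J(b'-v)-J(b-v)\|_*\le C\phi_{1+|b|}(|b-b'|).
\end{equation}
By \eqref{eq:J}, the function is comparable to $\phi_{|v-b|}(|b-b'|)$. If $p\ge2$ or $|b|+|b-b'|\ge2$, it is bounded pointwise by the right-hand side. Otherwise it is at most $C|v-b|^{-\gamma}|b-b'|$, and \eqref{eq:level} applies. This proves the claim.

Integrating \eqref{eq:morrey} with $b=y_1$ and $b'=v(y)$, we get $\|f\|_*\le C\eps$. Part (a) follows from Lemma~\ref{lem:linear}(b) with $\varrho=1/2$.

For (b), take $\varrho=1/8$. Then $\|Z\|_{C^\kappa(\R^n)}\le C\eps$ by (a). If $p\ge2$, then $\gamma=0$ and $|f|\le C\eps$. If $p<2$, then \eqref{eq:f} and $|v(x)|\le1$ give
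\[
|f(x)|\le C\cE(u,\lo;0,1)+C\Delta_{v(x)}(u,v;0,1).
\]
By \eqref{eq:morrey}, the last term has $*$-norm at most $C\int_{B_1}\phi_{1+|u|}(|u-v|)\le CX$. In both cases $f=f_1+f_2$ with $|f_1|\le C\eps$ and $\|f_2\|_*\le CX$. Apply Lemma~\ref{lem:linear}(a) and set $\ell'(y):=y_1+U_1(0)+\nabla U_1(0)\cdot y$.
\end{proof}

\section{Decay of the flux excess}\label{sec:decay}

\subsection{An estimate on thin slabs}

For $p<2$ the excess $\cE$ carries the weight $|y_1-c|^{p-2}$. The next lemma shows that $u-\lo$ cannot concentrate where this weight is large.

\begin{lemma}\label{lem:slab}
Let $p<2$, and let $u$ be a weak solution in a neighbourhood of $\overline{B_1}$. Put $z:=u-\lo$, $E:=E(u,\lo;0,1)$ and $M:=|\mu|(B_1)$. For all $c\in\R$ and $0<t\le1/4$,
\[
\int_{B_{1/4}\cap\{|y_1-c|\le t\}}\min\{|z|,t\}\dd y\le Ct(E+M).
\]
\end{lemma}

\begin{proof}
\textbf{Step 1: decay with a fixed slope.}
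Suppose that $E+M\le\eps_2$, with $\eps_2$ so small that Lemma~\ref{lem:flat} applies to the replacement $v$ with $\eps=C(E+M)$. Put $b:=v(0)$. Then $|b|\le C(E+M)$, and $|v-\lo-b|\le C(E+M)|y|^\kappa$ in $B_{1/8}$. For $\vartheta<1/8$ we have
\[
\phi_{\vartheta+|y_1|}(|z-b|)\le
\begin{cases}
C(E+M)|y_1|^{-\gamma}|y|^\kappa+C\vartheta^{-\gamma}\phi_1(|w|)&\text{in }B_{1/8},\\
C\vartheta^{-\gamma}\big(\phi_{1+|y_1|}(|z|)+|b|\big)&\text{outside }B_{1/8}.
\end{cases}
\]
Integrate these bounds, and use $\beta-\gamma=sp-1$ and \eqref{eq:comparison}. This gives
\[
\vartheta E(u,\lo+b;0,\vartheta)\le C(\vartheta^\kappa+\vartheta^{sp})(E+M)+C_\vartheta(\tau E+C_\tau M).
\]
Fixing first $\vartheta$ and then $\tau$, we make the right-hand side at most $\frac12E+CM$.

\smallskip\noindent\textbf{Step 2: iteration down to the scale $t$.}
Let $\rho_i:=\vartheta^i/4$, and choose $N$ with $\rho_{N+1}<t\le\rho_N$. For $x\in B_{1/2}$ put
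\[
P(x):=E+\sum_{i=0}^N\rho_id(x,\rho_i).
\]
We claim that
\begin{equation}\label{eq:slabpoint}
\fint_{B_{\rho_N}(x)}\min\{|z|,t\}\dd y\le CP(x).
\end{equation}
This is trivial unless $P(x)\le c_0\rho_N$, where $c_0$ is a small constant fixed below. Start from $b_0:=0$, and write $e_i:=\rho_iE(u,\lo+b_i;x,\rho_i)$, so that $e_0\le CE$. If $e_i/\rho_i+d(x,\rho_i)\le\eps_2$, then Step~1 and scaling provide $b_{i+1}$ with
\[
e_{i+1}\le\tfrac12e_i+C\rho_id(x,\rho_i),\qquad|b_{i+1}-b_i|\le C\big(e_i+\rho_id(x,\rho_i)\big).
\]
As long as this construction continues, $\sum_ie_i\le C_1P(x)$. If $(C_1+1)c_0\le\eps_2$, it therefore continues up to $i=N$, and $e_N+|b_N|\le CP(x)$. By Lemma~\ref{lem:excess}(i), the mean of $\min\{|z-b_N|,\rho_N\}$ over $B_{\rho_N}(x)$ is at most $Ce_N$. This proves \eqref{eq:slabpoint}.

\smallskip\noindent\textbf{Step 3: integration.}
Let $\Sigma:=B_{1/2}\cap\{|x_1-c|\le2\rho_N\}$. It contains $B_{\rho_N}(y)$ for every $y$ in the slab of the statement. By Fubini's theorem and \eqref{eq:slabpoint}, the integral in the statement is at most $C\int_\Sigma P$. Since $\int_\Sigma|\mu|(B_{\rho_i}(x))\dd x\le C\rho_N\rho_i^{n-1}M$, we obtain
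\[
\int_\Sigma P\dd x\le C\rho_N\Big(E+M\sum_i\rho_i^\beta\Big)\le Ct(E+M).\qedhere
\]
\end{proof}

\subsection{The recurrence}

\begin{proposition}\label{prop:step}
There are $\theta_1,\theta_2\in(0,1/2)$ and $C$, depending only on $n,p,s$, with the following property. Let $u$ be a local SOLA, let $B_r(x)\Subset\Omega$, and let $\ell$ be affine. Then, for some $\theta\in\{\theta_1,\theta_2\}$ and some affine $\ell'$,
\begin{equation}\label{eq:step}
\cE(u,\ell';x,\theta r)\le\frac12\cE(u,\ell;x,r)+C\frac{|\mu|(\overline{B_r(x)})}{r^{n-\beta}} .
\end{equation}
\end{proposition}

\begin{proof}
It is enough to treat weak solutions. Indeed, apply the result to the approximations $u_j$. The functions $\ell_j'$ have bounded coefficients by Lemma~\ref{lem:excess}(iii). Along a subsequence they converge and $\theta$ is constant, and Lemma~\ref{lem:excess}(iv) permits passage to the limit.

By scaling, take $x=0$, $r=1$ and $\ell(0)=0$. Write $\eps:=\cE(u,\ell;0,1)$ and $M:=|\mu|(B_1)$. Let $\eta\in(0,1)$ be a constant that will be fixed last. If $M\ge\eta\eps$, then $\ell'=\ell$ satisfies \eqref{eq:step} by Lemma~\ref{lem:excess}(ii). So assume $M<\eta\eps$. Let $v$ be the replacement of $u$. By Lemma~\ref{lem:comparison},
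\[
X:=\int_{B_1}\phi_{|\nabla\ell|}(|w|)\dd y\le\eta'\eps,
\]
where $\eta'$ can be made as small as we wish by decreasing $\eta$. We assume $\eta'\le1$. We shall find $\theta$ and $\ell'$ with $\Delta_c(u,\ell';0,\theta)\le\eps/2$ whenever $|c-\ell'(0)|\le\theta|\nabla\ell'|$.

\smallskip\noindent\textbf{Case 1: $\eps\le\eps_0|\nabla\ell|^m$, with $\eps_0$ small.}
By scaling, $\ell=\lo$ and $\eps\le\eps_0$. Lemma~\ref{lem:comparison} gives $E(v,\lo;0,1)\le C\eps$. Put $B:=B_{1/32}$ and $\zeta:=\varpi(C\eps_0)+\eta'$. Lemma~\ref{lem:flat} provides $\ell'$ with $|\ell'-\lo|\le C\eps(1+|y|)$ and
\[
|v-\lo|\le C\eps,\qquad|v-\ell'|\le C\eps(|y|^{1+\beta}+\zeta)\qquad\text{in }B .
\]
Let $\eps_0\le\theta\le1/32$. For small $\eps_0$ we have $|\nabla\ell'-e_1|\le1/2$, and every admissible level satisfies $|c|\le1$. We estimate $\Delta_c(u,\ell';0,\theta)$ by $I_1+I_2+I_3$. Here $I_1$ is the part of the integral outside $B$. The terms $I_2$ and $I_3$ are the integrals over $B$ for the pairs $(v,\ell')$ and $(u,v)$.

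For $R\ge1$, \eqref{eq:J} and \eqref{eq:level} give $\int_{B_R}|J(\ell'-c)-J(\lo-c)|\le C\eps R^{n+m}$. Summing over dyadic $R$, we get $\Delta_c(\lo,\ell';0,1)\le C\eps$. Hence
\[
I_1\le C\theta^\beta\big(\Delta_c(u,\lo;0,1)+\Delta_c(\lo,\ell';0,1)\big)\le C\theta^\beta\eps .
\]
For $\theta\le R\le1/32$ we have
\[
\int_{B_R}|J(v-c)-J(\ell'-c)|\dd y\le C\eps R^{n+p-2}(R^{1+\beta}+\zeta).
\]
For $p\ge2$ this holds because $|\ell'-c|+|v-\ell'|\le CR$ in $B_R$, and for $p<2$ it follows from \eqref{eq:level}. A dyadic summation yields
\[
I_2\le C\eps\big(\theta^\beta|\log\theta|+\zeta/\theta\big).
\]

Finally, $I_3\le C_\theta\int_B|J(u-c)-J(v-c)|$. For $p\ge2$ this is at most $C_\theta X$, since $|v-c|\le C$ in $B$. For $p<2$, fix $t\in(0,1/4]$ and require $\eps_0$ to be so small that $|v-\lo|\le t/4$ in $B$. Put
\[
z:=u-\lo,\qquad S:=\{y\in B:|y_1-c|+|z|\le t\}.
\]
On $B\setminus S$ we have $|v-c|+|w|\ge t/2$, so the integrand is at most $Ct^{-\gamma}\phi_1(|w|)$. On $S$ we compare both $u$ and $v$ with $\lo$. First,
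\[
\int_S|J(v-c)-J(\lo-c)|\dd y\le C\eps\int_S|y_1-c|^{-\gamma}\dd y\le Ct^m\eps .
\]
Next, decompose $S$ into the sets where $|y_1-c|+|z|\in(t_i/2,t_i]$, with $t_i:=2^{-i}t$. By \eqref{eq:J} and Lemma~\ref{lem:slab},
\[
\int_S|J(u-c)-J(\lo-c)|\dd y\le C\sum_{i\ge0}t_i^{-\gamma}\int_{B\cap\{|y_1-c|\le t_i\}}\min\{|z|,t_i\}\dd y\le Ct^m\eps .
\]
For every $p$ we have thus shown that
\[
\Delta_c(u,\ell';0,\theta)\le\big[C\theta^\beta|\log\theta|+C_\theta\big(t^m+\varpi(C\eps_0)+t^{-\gamma}\eta'\big)\big]\eps .
\]
Choose $\theta=\theta_1$, then $t$, then $\eps_0$, and then an upper bound for $\eta'$, so that the bracket is at most $1/2$.

\smallskip\noindent\textbf{Case 2: $\eps>\eps_0|\nabla\ell|^m$.}
The number $\eps_0$ is now fixed. By scaling, $\eps=1$ and $|\nabla\ell|\le C$. Taking the level $c=0$ in $\cE$, we see that $T(u)\le C$. By \eqref{eq:young}, $\int_{B_1}|w|^m$ tends to zero with $\eta'$, and in particular $T(v)\le C$. Let $\ell'$ be the tangent affine function of $v$ at the origin. By \eqref{eq:lip} and Lemma~\ref{lem:modulus}, its coefficients are bounded, and $|v-\ell'|\le C|y|\omega(|y|)$ in $B_{1/2}$. For admissible $c$ we have $|\ell'-c|\le C(\theta+|y|)$, and so
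\[
|J(v-c)-J(\ell'-c)|\le C(\theta+|y|)^m\omega(|y|)^{m_*}\qquad\text{in }B_{1/2}.
\]
Splitting as in Case~1, now at radius $1/2$, we obtain
\[
\Delta_c(u,\ell';0,\theta)\le C\theta^\beta+C\int_{\R^n}\frac{\omega(\theta|y|)^{m_*}}{(1+|y|)^{n+\beta}}\dd y+C_\theta\int_{B_{1/2}}\phi_{|v-c|}(|w|)\dd y .
\]
Choose $\theta=\theta_2$ so that the first two terms add up to at most $1/4$. Since $|v-c|\le C$ in $B_{1/2}$, \eqref{eq:young} shows that the last term is at most $1/4$ when $\eta'$ is small. This fixes $\eta'$ and $\eta$.
\end{proof}

\section{Pointwise potential estimates and gradient continuity}\label{sec:proofs}

Define $\sigma$ by $\min\{\theta_1,\theta_2\}^\sigma=1/2$.

\begin{lemma}\label{lem:iteration}
Let $u$ be a local SOLA, let $B_{2r_0}(x)\Subset\Omega$, and suppose that $\Ipot(x,2r_0)<\infty$. Then the expansion \eqref{eq:expansion} holds at $x$ for a unique pair. Moreover, starting from any affine $\ell_0$, there are radii $r_k$ with $r_{k+1}/r_k\in\{\theta_1,\theta_2\}$ and affine functions $\ell_k$ with slopes $a_k$, such that $\cE_k:=\cE(u,\ell_k;x,r_k)$ tends to zero and
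\begin{gather}
\cE_k\le\Big(\frac{r_k}{r_0}\Big)^\sigma\cE_0+C\int_{r_k}^{2r_0}\Big(\frac{r_k}\rho\Big)^\sigma d(x,\rho)\frac{\dd\rho}\rho,\label{eq:decay}\\
|F(Du(x))-F(a_k)|\le C\big(\cE_k+\Ipot(x,2r_k)\big),\label{eq:flux}\\
\fint_{B_r(x)}|u-u_*(x)|^m\dd y\le Cr^m\big(|a_0|^m+\cE_0+\Ipot(x,2r_0)\big)\qquad(r\le r_0).\label{eq:maximal}
\end{gather}
\end{lemma}

\begin{proof}
Repeated use of Proposition~\ref{prop:step} gives
\[
\cE_{k+1}\le\frac12\cE_k+C\int_{r_k}^{2r_k}d(x,\rho)\frac{\dd\rho}\rho,
\]
and the intervals $(r_k,2r_k)$ are disjoint. Since $2^{j-k}\le(r_k/r_j)^\sigma$ for $j\le k$, this yields \eqref{eq:decay}. It also yields $\sum_{j\ge k}\cE_j\le2\cE_k+C\Ipot(x,2r_k)$.

Put $b_k:=\ell_k(x)$ and $t_k:=|a_{k+1}-a_k|+|b_{k+1}-b_k|/r_k$. By \eqref{eq:J} and Lemma~\ref{lem:excess}(iii),
\[
|F(a_{k+1})-F(a_k)|\le C\phi_{|a_k|}(t_k)\le C(\cE_k+\cE_{k+1}).
\]
Hence $F(a_k)$ converges. Therefore $a_k$ converges to a vector $Du(x)$, and \eqref{eq:flux} holds. Also $\sup_k|a_k|^m\le CG$, where $G$ is the bracket in \eqref{eq:maximal}.

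By \eqref{eq:young} and Lemma~\ref{lem:excess}(i), the quantities $t_k^m$ and $\fint_{B_{r_k}(x)}(|u-\ell_k|/r_k)^m$ are at most $CG$ and tend to zero. Thus $b_k$ has a limit $u_*(x)$, and $|u_*(x)-b_k|/r_k\le\sum_{j\ge k}2^{k-j}t_j$. This proves \eqref{eq:expansion} and \eqref{eq:maximal} along the radii $r_k$. They extend to all radii because consecutive radii are comparable. Uniqueness holds because an affine function that is $o(r)$ in the mean vanishes.
\end{proof}

Let $|y-x|\le r_k/2$, and suppose that the potential is finite at $y$. Apply the lemma at $y$, starting from the radius $r_k/2$ and the function $\ell_k$. By Lemma~\ref{lem:excess}(ii), the initial excess is at most $C\cE_k$. Using \eqref{eq:flux} at both points, we obtain
\begin{equation}\label{eq:two}
|F(Du(y))-F(Du(x))|\le C\big(\cE_k+\Ipot(x,2r_k)+\Ipot(y,r_k)\big).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:riesz}]
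Apply Lemma~\ref{lem:iteration} with $r_0=R/2$ and a constant $\ell_0$. The infimum of $\cE_0$ over all constants is at most $C\cA(u;x_0,R)^m$. Hence \eqref{eq:flux} with $k=0$ gives \eqref{eq:riesz}.

For $y\in B_r(x)$ we have $\Ipot(y,r)\le C\int_{B_{2r}(x)}|y-\xi|^{\beta-n}\dd|\mu|(\xi)$. Minkowski's inequality then gives
\begin{equation}\label{eq:Lt}
\Big(\fint_{B_r(x)}\Ipot(y,r)^t\dd y\Big)^{1/t}\le C_t\,d(x,2r),\qquad1\le t<\frac n{n-\beta}.
\end{equation}
In particular the potential is finite almost everywhere, and $u_*=u$ almost everywhere.

Let $B_R(x')\Subset\Omega$ be any ball, and put $G(x):=\cA(u;x',R)^m+\Ipot(x,R/2)$. For $x,y\in B_{R/16}(x')$, use \eqref{eq:maximal} at both points with $r_0=R/4$, $r=2|x-y|$ and constant $\ell_0$. Comparing the two estimates on $B_{r/2}(x)$, we find
\begin{equation}\label{eq:hajlasz}
|u_*(x)-u_*(y)|\le C|x-y|\big(G(x)^{1/m}+G(y)^{1/m}\big).
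\end{equation}
Now let $p>2-\beta/n$, that is, $nm/(n-\beta)>1$, and let $1<q<nm/(n-\beta)$. Then $G^{1/m}\in L^q$ by \eqref{eq:Lt}, so $u\in W^{1,q}_{\rm loc}(\Omega)$ by Haj\l asz's theorem \cite{Ha}. The weak gradient is the approximate gradient almost everywhere, and hence $\nabla u=Du$ almost everywhere.

Take $t:=\max\{1,q/m\}$. By \eqref{eq:two} and \eqref{eq:Lt}, the $L^t$ mean of $F(\nabla u)-F(Du(x_0))$ over $B_{r_k/2}(x_0)$ is at most $C_t(\cE_k+\Ipot(x_0,4r_k))$, which tends to zero. By \eqref{eq:J} and \eqref{eq:young},
\[
\fint_{B_r(x_0)}|\nabla u-Du(x_0)|^q\dd y\longrightarrow0\qquad\text{as }r\to0 .
\]
If $sp>n$, then $nm/(n-\beta)>n$ and we may take $q>n$. Morrey's inequality for $u-Du(x_0)\cdot y$ then gives Fr\'echet differentiability at $x_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:osc}]
Apply Lemma~\ref{lem:iteration} at $x$ with $r_0=R/2$ and constant $\ell_0$. Choose $k$ with $r_{k+1}<2|x-y|\le r_k$. Since $r_k\simeq|x-y|$, estimates \eqref{eq:two} and \eqref{eq:decay} give \eqref{eq:osc}.

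With $r:=|x-y|$, each integral in \eqref{eq:osc} is at most $\Ipot(\xi,\sqrt{rR})+(r/R)^{\sigma/2}\Ipot(\xi,R)$. If the potential tends to zero locally uniformly, then $Du$ is therefore defined everywhere and continuous. By \eqref{eq:hajlasz}, $u_*$ is locally Lipschitz. Its gradient equals $Du$ almost everywhere, so $u_*\in C^1(\Omega)$.

Suppose that $\mu=f\in L^{n/\beta,1}$, and let $f^{**}$ be the running average of the decreasing rearrangement of $f$. Then
\[
\sup_x\Ipot(x,r)\le C\int_0^{|B_r|}t^{\beta/n}f^{**}(t)\frac{\dd t}t\longrightarrow0\qquad\text{as }r\to0,
\]
and the local version follows by restriction. Finally, if $d(x,\rho)\le C_0\rho^a$, then \eqref{eq:osc} shows that $F(Du)$ is locally H\"older continuous. The same is then true of $Du$.
\end{proof}

\section{Optimality of the potential}\label{sec:sharp}

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
Choose $\alpha\in(0,1)$ with $(1-\alpha m)q>1$. For a large constant $N$ put $\langle t\rangle:=(N^2+t^2)^{1/2}$, and define
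\[
u(x):=x_1\langle\log|x|\rangle^\alpha .
\]
Then $u\in W^{1,p}_{\rm loc}\cap L^m_{sp}$, and $\partial_1u\ge\frac12\langle\log|x|\rangle^\alpha$ is unbounded near the origin.

Fix $r>0$ and put $\eps:=1/\langle\log r\rangle\le1/N$. We can write
\[
U(y):=\frac{u(ry)}{r\langle\log r\rangle^\alpha}=y_1+\eps z(y),\qquad|z(y)|\le|y|\,\big|\log|y|\big|,
\]
where $z$ is bounded in $C^2(B_{3/2}\setminus B_{1/2})$ uniformly in $r$. Let $|\xi|=1$ and $a:=\nabla U(\xi)$, so that $|a|\simeq1$ for large $N$. By \eqref{eq:J},
\begin{align*}
|J(U(\xi)-U(\xi+h))+J(a\cdot h)|&\le C\eps|h|^2\big(|a\cdot h|^{p-2}+|h|^{p-2}\big)&&(|h|<1/2),\\
|J(U(\xi)-U(\xi+h))+J(h_1)|&\le C\eps|h|\log^p(2+|h|)\big(|h_1|^{p-2}+|h|^{p-2}\big)&&(|h|\ge1/2).
\end{align*}
Both right-hand sides are integrable against $|h|^{-n-sp}$ on their domains. The odd functions $J(a\cdot h)$ and $J(h_1)$ have mean zero on spheres. Hence the truncated integrals defining $(-\Delta_p)^sU(\xi)$ converge and are bounded by $C\eps$.

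After scaling back, the truncated integrals for $u$ converge at each $x\ne0$ to a value $f(x)$, and they are bounded by
\[
C|x|^{-\beta}\langle\log|x|\rangle^{\alpha m-1}.
\]
By dominated convergence, $u$ is a weak solution in $B_1$ with $\mu=f\dd x$. For large $N$ this majorant is radially decreasing. Therefore
\[
f^*(t)\le Ct^{-\beta/n}\langle\log t\rangle^{\alpha m-1},\qquad d(x,\rho)\le C\langle\log\rho\rangle^{\alpha m-1}\quad\text{for all }x .
\]
Both integrability claims now follow from $(1-\alpha m)q>1$.
\end{proof}

\end{document}
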